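# Stable inhomogeneous Einstein manifolds of positive scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $4n+3\ge 7$ we exhibit a compact, simply connected, inhomogeneous Einstein manifold of positive scalar curvature that is strictly stable, and is dynamically stable under the Ricci flow. In dimension 7 we also obtain infinitely many homotopy types of strictly stable positive Einstein manifolds. The main tool is a gap theorem: on a compact 3-Sasakian manifold, the Einstein operator has only three possible non-positive eigenvalues.

## 1. Introduction

Let $(M,g)$ be a compact Einstein manifold with $\mathrm{Ric}=Eg$ and $E>0$. The *Einstein operator* is $\mathcal E=\Delta_L-2E$, acting on trace-free, divergence-free symmetric 2-tensors (tt-tensors). Its number of negative eigenvalues is the *coindex*, and the dimension of its kernel is the *nullity*. The metric is *semistable* if $\mathcal E\ge0$ and *strictly stable* if $\mathcal E>0$.

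A strictly stable metric is isolated in the Einstein moduli space and locally maximises the Yamabe functional. If in addition the first non-zero eigenvalue on functions satisfies $\lambda_1>2E$, it is dynamically stable under the Ricci flow [Kr]. See [SS] for a survey.

**Previous results.** Stable positive Einstein metrics are scarce. For four decades the only known ones were locally symmetric, going back to Koiso [Ko]. Schwahn, Semmelmann and Weingart [SSW] found the first non-symmetric example, $E_7/\mathrm{PSO}(8)$, and Schwahn [Sc] found many more normal homogeneous ones. To my knowledge, every example known so far is locally homogeneous.

For manifolds with real Killing spinors, other than space forms, the known results give instability [WW, SWW]. In particular, Semmelmann, Wang and Wang [SWW] proved that a Sasaki–Einstein manifold has coindex at least $b_2$. I know of no earlier stable example in this class.

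**New results.**

**Theorem A.** *For every $n\ge1$ there is a compact, simply connected 3-Sasakian manifold $M_n$ of dimension $4n+3$ that is strictly stable and dynamically stable, and whose isometry group acts with cohomogeneity at least 4.*

Thus stability does not force local homogeneity. Since the $M_n$ carry real Killing spinors, such spinors do not force instability either.

The manifold $M_n$ is the link of the hyperkähler quotient of $S^7\mathbb C^2\oplus(\mathbb C^2)^n$ by $\mathrm{SU}(2)$. These cones were found as isolated symplectic singularities by Hanany, Kumaran, Liu and Schedler [HKLS]. What is new here is the stability.

To state the general result, let $M^{4n+3}$ be 3-Sasakian. Then $E=4n+2$, and the cone $C=(0,\infty)\times M$ is hyperkähler, with complex structures $I_1,I_2,I_3$. Put $X=r\partial_r$. The fields $\xi_a=I_aX$ generate an isometric action of $\mathrm{Sp}(1)$. A form $\varphi$ has *weight* $k$ if $L_{\xi_1}\varphi=ik\varphi$. We write $H^q(C,\Omega^p)_k$ for the weight $k$ part of the Dolbeault cohomology of $(C,I_1)$.

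**Theorem B.** *Let $M^{4n+3}$, $n\geq1$, be a compact connected 3-Sasakian manifold.*

1. *Every non-positive eigenvalue of $\mathcal E$ belongs to $\{-8n,\,-(4n+1),\,0\}$.*
2. *The multiplicity of $-8n$ is $3b_2(M)$, and $b_2(M)\le\dim H^1(C,\Omega^1)_0$.*
3. *If $-1\in\mathrm{Sp}(1)$ acts trivially, then $-(4n+1)$ is not an eigenvalue. The coindex is then exactly $3b_2(M)$.*
4. *If $H^1(C,\Omega^2)_2=0$, then the nullity is zero.*

**Theorem C.** *There are infinitely many homotopy types of compact 7-manifolds carrying strictly stable and dynamically stable Einstein metrics of positive scalar curvature.*

**Theorem D.** *Every homogeneous 3-Sasakian manifold of dimension at least 7 is strictly stable, with the following exceptions.*

- *$\mathrm{SU}(n+2)/\mathrm S(\mathrm U(n)\times \mathrm U(1))$ has coindex 3 and nullity 0.*
- *$G_2/\mathrm{Sp}(1)$ and $\mathrm{SO}(7)/(\mathrm{SO}(3)\times\mathrm{Sp}(1))$ have coindex 0 and nullity 21.*

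**Method.** The key idea comes from the work of Homma and Semmelmann on quaternion-Kähler manifolds [HS]. One applies to a low eigensection a first-order operator that commutes with the Laplacian. If the eigenvalue is forbidden on the target bundle, the result must vanish.

We run this argument on the hyperkähler cone, using the standard correspondence between eigentensors on $M$ and homogeneous harmonic tensors on $C$ [GH, KS]. Proposition 6 is the analogue of [HS, Theorem B] for all weights, and it needs no smooth quaternion-Kähler base. The surviving tensors define Dolbeault classes. For $M_n$ we show that the relevant groups vanish by Teleman's quantization theorem, which was used in a similar way for quiver moduli in [BBFPR].

## 2. Harmonic tensors on the cone

Put $m=4n+3$. Tensors are complexified where convenient, and 2-tensors are identified with endomorphisms. On $C$ we have $\nabla X=\mathrm{Id}$, and the curvature annihilates $X$ and the $\xi_a$. A tensor $s$ has *degree* $\nu\in\mathbb C$ if $\nabla_Xs=\nu s$. Then $\nabla s$ has degree $\nu-1$.

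Let $\Delta$ be the Lichnerowicz Laplacian of $C$, and call $s$ *harmonic* if $\Delta s=0$. On forms, $\Delta$ is the Hodge Laplacian. It commutes with parallel bundle maps. Since $C$ is Ricci-flat, it also commutes with $\nabla$ on functions and 1-forms, and with the divergence $\delta$ of 2-tensors. For a 2-tensor $T$, the Leibniz rule gives

$$\Delta(\iota_XT)=\iota_X\Delta T+2\delta T.\tag{1}$$

We use the standard separation of variables [GH, KS]. If $\gamma$ is a coclosed $p$-form on $M$ and $h$ is a tt-tensor, then

$$\Delta(r^{\nu+p}\gamma)=r^{\nu+p-2}\big(\Delta_M-(\nu+p)(\nu+m-1-p)\big)\gamma,\tag{2}$$

$$\Delta(r^{\nu+2}h)=r^{\nu}\big(\mathcal E-\nu(\nu+m-1)\big)h.\tag{3}$$

Both $r^{\nu+p}\gamma$ and $r^{\nu+2}h$ have degree $\nu$.

Let $\mathfrak s$ and $\mathfrak p$ be the bundles of skew and of symmetric endomorphisms commuting with all $I_a$. There are parallel orthogonal decompositions

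$$\mathrm{Sym}^2=\mathfrak p\oplus\bigoplus_aI_a\mathfrak s,\qquad \Lambda^2=\mathfrak s\oplus\bigoplus_aI_a\mathfrak p .$$

**Lemma 1.** *Let $s$ be a harmonic section of degree $\nu$ of $TC$, $\mathfrak p$ or $I_a\mathfrak p$. If $1-m<\operatorname{Re}\nu<0$, then $s=0$. If $\nu=0$, then $s$ is parallel.*

*Proof.* The forms in $I_2\mathfrak p$ have type $(2,0)+(0,2)$ for $I_1$. On such forms the Weitzenböck term involves only the Ricci tensor. So $\Delta=\nabla^*\nabla$ on all the listed bundles. Integration over $\{r=1\}$ gives

$$\nu(\nu+m-1)\int_M|s|^2=\int_M|\nabla^{\rm tan}s|^2\ge0 .$$

If $s\neq0$, then $\nu$ is real and lies outside $(1-m,0)$. For $\nu=0$ we get $\nabla s=0$. ∎

Call $\nu$ *low* if $-(2n+1)\le\operatorname{Re}\nu\le0$. Every real $\tau\le0$ equals $\nu(\nu+m-1)$ for some low $\nu$.

**Lemma 2.** *Let $\nu$ be low.*

*(a) Every harmonic 2-tensor of degree $\nu$ is divergence-free in both slots.*

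*(b) Let $A$ be a harmonic section of $\mathfrak s$ of degree $\nu$, and put $K=AX$. If $\nu\ne0$, then $K=0$. If $\nu=0$, then $\nabla K$ is a harmonic section of $\mathfrak s$.*

*Proof.* (a) The divergence is a harmonic 1-form of degree $\nu-1$, and $1-m<\operatorname{Re}\nu-1<0$. Apply Lemma 1.

(b) By (1) and (a), $K$ is harmonic of degree $\nu+1$. It is orthogonal to $X$. It is divergence-free because $\operatorname{tr}A=0$ and $\delta A=0$. Hence $K^\flat=r^{\nu+2}\kappa$ with $\kappa$ coclosed on $M$, and (2) gives

$$\Delta_M\kappa=\big(2(m-1)+\nu(\nu+m+1)\big)\kappa .$$

On coclosed 1-forms, $\Delta_M\ge2E=2(m-1)$, with equality exactly on Killing forms. So $K=0$ unless $\nu=0$, in which case $K$ is a Killing field of $C$.

Let $\nu=0$. We may take $A$ real. Then $\nabla K$ is skew, harmonic and of degree 0. Its component $P$ in $\bigoplus I_a\mathfrak p$ is parallel by Lemma 1. Since $\nabla_YK=AY+(\nabla_YA)X$, in an orthonormal frame we have

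$$|P|^2=\langle\nabla K,P\rangle=\langle A,P\rangle-\Big\langle X,\sum_i(\nabla_{e_i}(AP))e_i\Big\rangle .$$

The first term vanishes by orthogonality. The second vanishes by (a), applied to the harmonic tensor $AP$. So $P=0$. ∎

Define

$$\mathcal A_\nu=\{\alpha\in\Gamma(\mathfrak s\otimes\mathbb C):\ \Delta\alpha=0,\ \nabla_X\alpha=\nu\alpha,\ \iota_X\alpha=0\}.$$

Its elements are also annihilated by contraction with the $\xi_a$.

**Proposition 3.** *Let $\nu$ be low, with $\tau=\nu(\nu+m-1)\leq 0$. Then*

$$\ker(\mathcal E-\tau)\otimes\mathbb C\cong\mathcal A_\nu^{\oplus3}.$$

*If this space is non-zero, then $\nu\in[-2,0]$. Moreover $\mathcal A_{-2}$ is the space of pullbacks of harmonic 2-forms on $M$.*

*Proof.* Given $A_1,A_2,A_3\in\mathcal A_\nu$, the tensor $\sum I_aA_a$ is symmetric, trace-free, harmonic, divergence-free and annihilates $X$. It is therefore $r^{\nu+2}h$ for a tt-tensor $h$, and $\mathcal Eh=\tau h$ by (3). This map is injective.

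Conversely, let $\mathcal Eh=\tau h$ and write $\hat h=r^{\nu+2}h=B+\sum I_aA_a$, with $B$ in $\mathfrak p$ and $A_a$ in $\mathfrak s$. All components are harmonic of degree $\nu$. If $\nu\ne0$, then $\operatorname{Re}\nu<0$, and Lemmas 1 and 2 give $B=0$ and $A_a\in\mathcal A_\nu$.

If $\nu=0$, then $B$ is parallel. Put $K_a=A_aX$. Since $\nabla_XK_a=K_a$, Lemma 2 gives $A_a-\nabla K_a\in\mathcal A_0$. Also

$$\hat h-\sum I_a(A_a-\nabla K_a)=\nabla\Big(BX+\sum I_aK_a\Big)=\nabla(\hat hX)=0 .$$

So the map is surjective.

An element of $\mathcal A_\nu$ is $r^{\nu+2}\gamma$ with $\gamma$ coclosed on $M$. By (2),

$$\Delta_M\gamma=(\nu+2)(\nu+4n)\gamma=(\tau+8n)\gamma .\tag{4}$$

If $\gamma\neq0$, then $\tau\ge-8n$, which means $\nu\in[-2,0]$. For $\nu=-2$, $\gamma$ is harmonic. Conversely, a harmonic 2-form on $M$ pulls back to a harmonic form of degree $-2$, and this lies in $\mathfrak s$ by Lemma 1. ∎

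The next estimate is known in substance (compare [CH]). We include the short proof.

**Lemma 4.** *Unless $M$ is the round sphere, $\lambda_1\ge 8n+8>2E$.*

*Proof.* Suppose $f$ has eigenvalue $\nu(\nu+m-1)$ with $0<\nu<2$. Then $u=r^\nu f$ is harmonic, and $\nabla du$ is harmonic of degree $\nu-2\in(-2,0)$. By Lemmas 1 and 2, $0=\iota_X\nabla du=(\nu-1)du$. So $\nu=1$, the eigenvalue is $m$, and Obata's theorem applies. ∎

## 3. The gap theorem

We use the complex structure $I=I_1$. Put $J=I_2$ and $\bar Z=\frac12(X+i\xi_1)=X^{0,1}$. Let $\|\cdot\|$ be the $L^2$-norm over $\{r=1\}$.

**Lemma 5.** *Let $\varphi$ be a harmonic $(p,1)$-form of real degree $\nu$ and weight $k$, with $\iota_{\bar Z}\varphi=0$. Then*

$$\|\bar\partial\varphi\|^2=(\nu+p+1-k)(\nu+2n+1)\|\varphi\|^2 .$$

*If $\varphi$ is $\bar\partial$-exact on $C$, then $\varphi=0$.*

*Proof.* We have $\nabla_Y\bar Z=Y^{0,1}$, and the curvature annihilates $\bar Z$. As in (1),

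$$\Delta(\iota_{\bar Z}\varphi)=\iota_{\bar Z}\Delta\varphi+2\bar\partial^*\varphi .$$

So $\bar\partial^*\varphi=0$, and hence $\bar\partial^*\bar\partial\varphi=0$. Since $L_X\varphi=(\nu+p+1)\varphi$, Cartan's formula gives

$$\iota_{\bar Z}\bar\partial\varphi=t\varphi,\qquad t=\tfrac12(\nu+p+1-k).$$

Let $f(r)\ge0$ be a non-zero bump function. The adjoint of $\bar\partial f\wedge$ is $(f'/r)\iota_{\bar Z}$. Therefore

$$0=\int_C\langle\bar\partial\varphi,\bar\partial(f\varphi)\rangle=\|\bar\partial\varphi\|^2\int fr^{2\nu+m-2}dr+t\|\varphi\|^2\int f'r^{2\nu+m-1}dr .$$

Integration by parts gives $\|\bar\partial\varphi\|^2=t(2\nu+m-1)\|\varphi\|^2$, as claimed.

Finally, $\bar\partial^*(f\varphi)=f\bar\partial^*\varphi-(f'/r)\iota_{\bar Z}\varphi=0$. If $\varphi=\bar\partial u$, then $\int_C f|\varphi|^2=\int_C\langle\bar\partial^*(f\varphi),u\rangle=0$. ∎

The group $\mathrm{Sp}(1)$ rotates the $I_a$, so it preserves $\mathfrak s$ and acts on the finite-dimensional space $\mathcal A_\nu$. The weights are integers, symmetric about 0, and $-1$ acts on weight $k$ by $(-1)^k$.

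**Proposition 6.** *Let $-2<\nu\le0$, and let $0\neq\alpha\in\mathcal A_\nu$ have weight $k\ge0$. Then one of the following holds.*

*(i) $\nu=k-2$, and $\alpha$ represents a non-zero class in $H^1(C,\Omega^1)_k$.*

*(ii) $\nu=k=0$, and $H^1(C,\Omega^2)_2\neq0$.*

*Proof.* The form $\alpha$ has type $(1,1)$, and Lemma 5 gives

$$\|\bar\partial\alpha\|^2=(\nu+2-k)(\nu+2n+1)\|\alpha\|^2 .$$

If $\bar\partial\alpha=0$, then (i) holds.

Otherwise put $\beta=(\bar\partial\alpha)(J\cdot,J\cdot,J\cdot)\ne0$. Both $\bar\partial$ and $J$ commute with $\Delta$, so $\beta$ is a harmonic $(2,1)$-form of degree $\nu-1$.

On $(p,q)$-forms, $L_{\xi_1}=\nabla_{\xi_1}+i(p-q)$. The $(1,2)$-form $\bar\partial\alpha$ has weight $k$, and $J$ is parallel. Hence $\beta$ has weight $k+2$.

We claim that $\iota_{\bar Z}\beta=0$. The $(1,0)$-field $W=J\bar Z$ is a combination of $\xi_2$ and $\xi_3$, so $\iota_W\alpha=0$. For $(0,1)$-vectors $U,V$ we have $\nabla_UW=JU$, and $(\nabla_W\alpha)(U,V)=0$ by type. Thus

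$$\bar\partial\alpha(W,U,V)=(\nabla_U\alpha)(V,W)+(\nabla_V\alpha)(W,U)=-\alpha(V,JU)-\alpha(JV,U).$$

This vanishes because $\alpha$ is $J$-invariant, which proves the claim.

Lemma 5 now applies to $\beta$ and gives

$$\|\bar\partial\beta\|^2=(\nu-k)(\nu+2n)\|\beta\|^2 .$$

Since $\nu+2n>0$, we obtain $0\ge\nu\ge k\ge0$. So $\nu=k=0$ and $\bar\partial\beta=0$. By Lemma 5, the class of $\beta$ in $H^1(C,\Omega^2)_2$ is non-zero. ∎

**Proof of Theorem B.** By Propositions 3 and 6, only $\nu=-2,-1,0$ occur. The corresponding eigenvalues are $-8n$, $-(4n+1)$ and $0$. This proves (1).

The elements of $\mathcal A_{-2}\cong H^2(M,\mathbb C)$ are closed and have weight 0. They inject into $H^1(C,\Omega^1)_0$ by Lemma 5. This proves (2).

The weights of $\mathcal A_{-1}$ are $\pm1$, so $-1\in\mathrm{Sp}(1)$ acts on it by $-1$. This proves (3).

The weights of $\mathcal A_0$ lie in $\{0,\pm2\}$. Consequently

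$$\mathcal A_0\text{ is a sum of trivial and adjoint representations of }\mathrm{Sp}(1).\tag{5}$$

If $\mathcal A_0\ne0$, it contains a non-zero vector of weight 0, and case (ii) applies. This proves (4). ∎

## 4. Proof of Theorem A

### 4.1 The manifolds

Let $G=\mathrm{SL}_2(\mathbb C)$, with Lie algebra $\mathfrak g$, and let

$$V=S^7\mathbb C^2\oplus(\mathbb C^2\otimes\mathbb C^n)\cong\mathbb H^{n+4}.$$

This is a quaternionic representation of $\mathrm{SU}(2)$. Let $\omega$ be its complex symplectic form. The maximal torus acts on $\mathbb H^{n+4}$ by $\mathrm{diag}(z^7,z^5,z^3,z,\dots,z)$.

Since 7, 5 and 3 are pairwise coprime, the fixed space of an element $z\ne1$ is zero or a single coordinate line $\mathbb H$. On such a line the hyperkähler moment map of the torus vanishes only at 0. Hence $\mathrm{SU}(2)$ acts freely on the set $N$ of non-zero zeros of its hyperkähler moment map.

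The quotient $C=N/\mathrm{SU}(2)$ is therefore a smooth hyperkähler cone. Its link $M_n$ is a compact 3-Sasakian manifold of dimension $4n+3$ [BG, Ch. 13]. We check below that it is non-empty and connected. The element $-1\in\mathrm{Sp}(1)$ acts on $V$ in the same way as $-1\in\mathrm{SU}(2)$, so **it acts trivially on $M_n$**.

The complex moment map has components $\mu_x(v)=\frac12\omega(xv,v)$ for $x\in\mathfrak g$. Let $V_u$ denote the weight spaces of $V$, and put

$$R=\mathbb C[V]/(\mu),\qquad Y=\operatorname{Spec}R,\qquad \mathcal N=G\cdot V_{>0},\qquad U=Y\setminus\mathcal N .$$

Here $\mathcal N$ is the null cone. By the Kempf–Ness theorem, the closure of each $G$-orbit in $U$ contains a closed orbit through a point of $N$. That orbit has trivial stabiliser, so by dimension it is the original orbit. Thus $q:U\to U/G=(C,I_1)$ is a principal $G$-bundle, and $U$ is smooth of dimension $2n+5$.

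**Lemma 7.** *$M_n$ is non-empty, connected and simply connected.*

*Proof.* The variety $\mathcal N$ is irreducible of dimension at most $n+5$. It contains the non-zero vectors of each standard summand $\mathbb C^2$, and on these $\mu\ne0$. So $\dim(Y\cap\mathcal N)\le n+4$. Every component of $Y$ has dimension at least $2n+5$. Hence $U$ is dense in $Y$, the scheme $Y$ is a complete intersection, and $Y\setminus U$ has codimension at least $n+1\ge2$.

At a singular point $v$ of $Y$ we have $xv=0$ for some $0\ne x\in\mathfrak g$. As $V$ has no zero weight, either $v=0$ or $x$ is nilpotent. The kernel of a non-zero nilpotent element has dimension $n+1$, and the nilpotent lines form a $\mathbb P^1$. So the singular locus has dimension at most $n+2$, and codimension at least $n+3$ in $Y$.

The Zariski–Nagata–Grothendieck purity theorem [SGA2, X.3.3–3.4] says the following. Removing a closed subset does not change the category of finite étale covers, provided each local ring along that subset is regular of dimension $\ge2$ or a complete intersection of dimension $\ge3$.

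This applies to $Y\setminus U$. The cone $Y$ is contractible, so $U$ is connected and has no non-trivial connected finite cover. The same then holds for $M_n$. By Myers' theorem $\pi_1(M_n)$ is finite, so it is trivial. ∎

### 4.2 A vanishing lemma

Let $\Gamma=G\times\mathbb C^*$, with $\mathbb C^*$ acting on $V$ by scalars. Let $\mathbb C_k$ be the character $t^k$. Consider the $\Gamma$-modules

$$\mathsf A=\mathfrak g\otimes\mathbb C_{-2},\qquad \mathsf B=V^*,\qquad \mathsf D=\mathfrak g^*.$$

We use the same letters for the associated trivial equivariant bundles. On $U$ there is a complex

$$\mathsf A\to \mathsf B\to \mathsf D\tag{6}$$

in degrees $-1,0,1$. The first map is $x\mapsto d\mu_x$, and the second is contraction with the fundamental vector fields. The first is injective and the second surjective on each fibre. The middle cohomology is $q^*\Omega^1_C$.

The graded exterior square of (6) is a complex $F^\bullet$ in degrees $-2,\dots,2$:

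$$S^2\mathsf A\to \mathsf A\otimes \mathsf B\to\Lambda^2\mathsf B\oplus(\mathsf A\otimes \mathsf D)\to \mathsf B\otimes \mathsf D\to S^2\mathsf D.\tag{7}$$

Its only cohomology is $q^*\Omega^2_C$, in degree 0. Up to non-zero constants, the maps $\Lambda^2\mathsf B\to\mathsf B\otimes\mathsf D\to S^2\mathsf D$ are again contractions.

The quotient $C/\mathbb C^*=\operatorname{Proj}R^G$ is projective. Applying GAGA to the weight $k$ part of the direct image of $\Omega^p_C$, and using that $G$ is reductive, gives

$$H^j(C,\Omega^p)_k=H^j(U,q^*\Omega^p_C\otimes\mathbb C_k)^\Gamma,\tag{8}$$

with algebraic cohomology on the right.

**Lemma 8.** *Let $W$ be one of $\mathsf A$, $\mathsf B$, $\mathsf D$, $\mathbb C_2$, or $F^p\otimes\mathbb C_2$. Then $H^j(U,\mathcal O\otimes W)^\Gamma$ vanishes for $j>0$, and equals $(R\otimes W)^\Gamma$ for $j=0$.*

*Proof.* We use the quantization theorem [Te], [HL, Thm. 3.29] (see also [BBFPR, §3.1]). Let a reductive group $\Gamma$ act linearly on $V$, with a chosen character. For each Kempf–Hesselink stratum $S$ of the unstable locus, let $\sigma$ be its destabilising one-parameter subgroup. Let $\eta$ be the $\sigma$-weight of the determinant of the conormal bundle of $S$ along the fixed set. Suppose that, for every stratum, all $\sigma$-weights of a module $W'$ are less than $\eta$. Then

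$$H^j(V,\mathcal O\otimes W')^\Gamma\cong H^j(V^{ss},\mathcal O\otimes W')^\Gamma\quad\text{for all }j.$$

For the character $t$ we have $V^{ss}=V\setminus\mathcal N$. One stratum is $\{0\}$, with $\sigma=(1,t^{-1})$ and $\eta=2n+8$. The others are

$$S_w=G\cdot(V_{\ge w}\setminus V_{>w}),\qquad\sigma_w=(\mathrm{diag}(t,t^{-1}),t^{-w}),\qquad w=1,3,5,7.$$

The group $\sigma_w$ acts on $V_u$ with weight $u-w$. The normal space of $S_w$ at $v\in V_w\setminus\{0\}$ is $V_{<w}$ modulo the line obtained by lowering $v$. Hence

$$\eta_w=\sum_{u<w}(w-u)\dim V_u-2 .$$

The $\sigma_w$-weights are $2w+\{0,\pm2\}$ on $\mathsf A$, the numbers $w-u$ on $\mathsf B$, $\{0,\pm2\}$ on $\mathsf D$, and $-2w$ on $\mathbb C_2$. After twisting by $\mathbb C_2$, the largest weights of $S^2\mathsf A$, $\mathsf A\otimes\mathsf B$ and $\Lambda^2\mathsf B$ are $2w+4$, $w+9$ and $12$. The maximum of these three numbers bounds the weights of every listed $W$. The weights of $\Lambda^i\mathsf A$ are at most $6w$. For the stratum $\{0\}$ the corresponding bounds are 2 and 6. This gives:

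| Stratum | $\{0\}$ | $S_1$ | $S_3$ | $S_5$ | $S_7$ |
|---|---|---|---|---|---|
| Bound for weights of $\Lambda^i\mathsf A\otimes W$ | 8 | 18 | 30 | 44 | 60 |
| $\eta$ | $8+2n$ | $18+2n$ | $28+6n$ | $40+10n$ | $54+14n$ |

For $n\ge1$ the theorem therefore applies to every $W'=\Lambda^i\mathsf A\otimes W$.

On $V^{ss}$, the Koszul complex $\Lambda^\bullet\mathsf A\otimes\mathcal O$ resolves $\mathcal O_U$. So $H^\bullet(U,\mathcal O\otimes W)^\Gamma$ is the cohomology of $(\Lambda^{\bullet}\mathsf A\otimes\mathbb C[V]\otimes W)^\Gamma$. This complex lies in non-positive degrees, and its degree zero cohomology is $(R\otimes W)^\Gamma$. ∎

### 4.3 Stability

**Proposition 9.** *For the cone over $M_n$, we have $H^1(C,\Omega^1)_0=0$ and $H^1(C,\Omega^2)_2=0$.*

*Proof.* By (8) and Lemma 8, these groups are computed by the invariant polynomial sections of (6), and of (7) twisted by $\mathbb C_2$. The first group is a quotient of $(R\otimes\mathsf D)^\Gamma=(\mathfrak g^*)^G=0$.

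For the second, a 1-cochain is an element $\theta\in(V^*\otimes V^*\otimes\mathfrak g^*)^G$. We view it as an equivariant map $x\mapsto\theta_x$ from $\mathfrak g$ to 1-forms on $V$ with linear coefficients.

Abbreviate $S^d=S^d\mathbb C^2$. The adjoint representation occurs once in $S^7\otimes S^7$ and once in $S^1\otimes S^1$. It does not occur in $S^7\otimes S^1=S^8\oplus S^6$. Hence

$$\theta_x|_v=\omega(Txv,\cdot)\qquad\text{for some }T\in\operatorname{End}_G(V)=\mathbb C\oplus\mathfrak{gl}_n .$$

Write $T=T_++T_-$, with $T_+$ self-adjoint and $T_-$ skew-adjoint for $\omega$. Then $\omega(T_+\cdot,\cdot)$ is an invariant element of $\Lambda^2\mathsf B$, and its coboundary is the $T_+$ part of $\theta$. So we may assume that $T=T_-\in\mathfrak{so}(n,\mathbb C)$.

Such a $T$ vanishes on $S^7$, and $x^2=-\det(x)\,\mathrm{Id}$ on $\mathbb C^2$. The coboundary of $\theta$ is therefore

$$\theta_x|_v(xv)=\omega(Txv,xv)=\det(x)\,\omega(Tv,v).$$

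If $\theta$ is a cocycle, the invariant quadratic $\omega(Tv,v)$ vanishes in $R$, so it lies in the span of the $\mu_y$. That span is the adjoint representation, which contains no non-zero invariant. So $\omega(Tv,v)=0$ on $V$. As $\omega(T\cdot,\cdot)$ is symmetric, $T=0$. ∎

Since $-1\in\mathrm{Sp}(1)$ acts trivially, Theorem B and Proposition 9 show that $M_n$ is strictly stable. It is not the round sphere, on which $-1$ acts antipodally. Lemma 4 gives $\lambda_1>2E$, so $M_n$ is dynamically stable.

### 4.4 Inhomogeneity

Being simply connected and not the round sphere, $M_n$ does not have constant curvature. By Tanno's theorem [Ta], [BG, Ch. 13], its Killing fields form $\mathfrak{sp}(1)\oplus\mathfrak{aut}$, where $\mathfrak{aut}$ consists of those preserving the 3-Sasakian structure.

A field $K\in\mathfrak{aut}$ extends to a triholomorphic field on $C$. It has the holomorphic Hamiltonian $\frac12\omega_C(X,K)$, of weight 2, where $\omega_C$ is the reduced complex symplectic form. By (8) and Lemma 8,

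$$H^0(C,\mathcal O)_2=(S^2V^*)^G=\{\omega(Tv,v):T\in\mathfrak{so}(n,\mathbb C)\}.$$

So $K=K_1+I_1K_2$, where $K_1$ and $K_2$ are induced by the isometric action of $\mathrm{SO}(n)$ on $V=\mathbb H^4\oplus(\mathbb H\otimes_{\mathbb R}\mathbb R^n)$. The field $I_1K_2$ is both Killing and a gradient, so it is parallel. It has degree 1, so it vanishes.

Thus $\mathrm{Sp}(1)\times\mathrm{SO}(n)$ surjects onto the identity component of the isometry group. An $\mathrm{SO}(n)$-orbit of four vectors in $\mathbb R^n$ has dimension at most $n(n-1)/2$, and at most $4n-10$ when $n\ge4$. The cohomogeneity of $M_n$ is therefore at least $4,7,9$ for $n=1,2,3$, and at least 10 for $n\ge4$. This proves Theorem A. ∎

## 5. Proof of Theorem C

Let $O_\ell$ be Hitchin's self-dual Einstein orbifold. It is $S^4$ with cone angle $2\pi/\ell$ along a Veronese $\mathbb{RP}^2$. We use two published results.

- Grove, Wilking and Ziller [GWZ, Theorems B, C] proved that the Konishi $\mathrm{SO}(3)$-bundle $H_\ell$ over $O_\ell$ is a smooth 3-Sasakian 7-manifold. They also proved that the universal cover of $H_{2k-1}$ is 2-connected with $\pi_3=\mathbb Z_k$.
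- Lock and Viaclovsky [LV], in proving the rigidity of Hitchin's metrics, showed that the deformation complex of the half conformally flat structure of $O_\ell$ has $H^1=0$. For $\ell\ge3$, its index is 3, with $\dim H^0=3$ and $H^2=0$.

Take $M=H_{2k-1}$ with $k\ge2$. These manifolds are distinguished by $\pi_3$. Since $b_2(M)=0$ and $-1$ acts trivially, $M$ is semistable by Theorem B. By Proposition 3, Lemma 4 and (5), it remains to exclude trivial and adjoint summands in $\mathcal A_0$.

Orient $O=O_{2k-1}$ so that $M$ is the frame bundle of $\Lambda^+$. Then $W^+=0$. Elements of $\mathcal A_0$ restrict to horizontal, anti-self-dual, coclosed 2-forms on $M$.

An invariant such form descends to a coclosed anti-self-dual form on $O$, so it is closed. It is then harmonic on $M$, whereas (4) gives it the eigenvalue 8. So it vanishes.

An adjoint summand descends to a non-zero $\Lambda^+$-valued anti-self-dual form $h$ with $(d^\nabla)^*h=0$. Regard $h$ as a section of $\Lambda^+\otimes\Lambda^-=\mathrm{Sym}^2_0$. In spinor notation the equation is

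$$\nabla^A_{A'}h_{B'C'AB}=0 .$$

In particular $h$ is divergence-free. At an Einstein metric with $W^+=0$, the linearisation of $W^+$ is a multiple of $\nabla^B_{(D'}\nabla^A_{A'}h_{B'C')AB}$, so it vanishes on $h$. Thus $h$ is a non-zero harmonic representative in $H^1$ of the deformation complex. This is a contradiction. ∎

## 6. Proof of Theorem D

A homogeneous 3-Sasakian manifold is either a round sphere or the Konishi $\mathrm{SO}(3)$-bundle $\pi:M\to Q$ over a Wolf space $Q^{4n}$ of a compact simple group $L$ [BG, Ch. 13]. Round spheres and their quotients are strictly stable, so we exclude $L=\mathrm{Sp}(n+1)$.

We have $b_2(M)=1$ for $L=\mathrm{SU}(n+2)$, and $b_2(M)=0$ otherwise. Theorem B gives the coindex. The nullity is $3\dim\mathcal A_0$, which we now compute.

**Step 1: $\mathrm{Sp}(1)$ acts trivially on $\mathcal A_0$.** The twistor space $\mathcal Z$ is a flag variety, so $H^1(\mathcal Z,\mathcal O)=H^1(\mathcal Z,T\mathcal Z)=0$ by Bott's theorem [Bo]. The symplectic form identifies $H^1(C,\Omega^1)_2$ with $H^1(C,TC)_0$. The latter is $H^1$ of an extension of $T\mathcal Z$ by $\mathcal O$, so it vanishes. By Proposition 6, $\mathcal A_0$ has no vector of weight 2. Now apply (5).

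**Step 2: reduction to $Q$.** We claim that $\mathcal A_0$ is the $8n$-eigenspace of the Hodge Laplacian on the complexified bundle $\mathfrak{sp}(n)\subset\Lambda^2T^*Q$.

By Step 1, an element of $\mathcal A_0$ is $r^2\pi^*\gamma$ for a section $\gamma$ of this bundle. Pairing $\delta\pi^*\gamma=0$ and (4) with basic forms gives $\delta\gamma=0$ and $\Delta_Q\gamma=8n\gamma$.

Conversely, suppose $\Delta_Q\gamma=8n\gamma$. The Einstein constant of $Q$ is $4(n+2)$. The coclosed 1-form $\delta\gamma$ has eigenvalue $8n<8(n+2)$, so it vanishes. Since $\pi^*\gamma$ is orthogonal to each $d\xi_a^\flat$, the form $\delta\pi^*\gamma$ is basic, and hence equals $\pi^*\delta\gamma=0$. By (2),

$$\Delta(r^2\pi^*\gamma)=(\Delta_M-8n)\pi^*\gamma .$$

This is an invariant section of $\mathfrak s$ annihilating $X$, so it is basic. It is also orthogonal to all basic forms, so it vanishes. This proves the claim.

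**Step 3: Casimir eigenvalues.** On the isotypic component of highest weight $\rho$, the operator $\Delta_Q$ acts by $8(n+2)c(\rho)$. Here $c$ is the Casimir eigenvalue, normalised to be 1 on the adjoint representation. The centre of $L$ acts trivially on $Q$, so $\rho$ lies in the root lattice. We need

$$c(\rho)=\frac{n}{n+2}<1 .$$

Outside type $C$, a non-zero dominant weight of the root lattice either dominates the highest root, so that $c\ge1$, or is the highest short root. This leaves three cases.

| $L$ | Representation | $c$ | $n/(n+2)$ |
|---|---|---|---|
| $\mathrm{SO}(d)$, $d\ge7$ odd | $\mathbb R^d$ | $\frac{d-1}{2(d-2)}$ | $\frac{d-4}{d-2}$ |
| $F_4$ | $\mathbb R^{26}$ | $2/3$ | $7/9$ |
| $G_2$ | $\mathbb R^7$ | $1/2$ | $1/2$ |

Equality holds exactly for $\mathrm{SO}(7)$ and $G_2$. In both cases $\mathbb R^7=\mathbb R^4\oplus\mathbb R^3$ under the isotropy group. The module $\mathfrak{sp}(n)$ contains this $\mathbb R^3$ once and does not contain $\mathbb R^4$. By Frobenius reciprocity $\dim\mathcal A_0=7$, so the nullity is 21. In all other cases it is 0. ∎

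*Remark.* The number $8n=\mathrm{scal}_Q/(2(n+2))$ is the bound of [HS, Theorem B]. Step 3 shows that $\mathrm{SO}(7)/(\mathrm{SO}(4)\times\mathrm{SO}(3))$ attains it. This space should be added to $G_2/\mathrm{SO}(4)$ in the remark following that theorem.
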